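# The moduli surface of quadratic rational maps with a marked point of period n is of general type for every n ≥ 6

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal M_2(n)$ be the moduli space of pairs $(f,p)$, where $f:\mathbb P^1\to\mathbb P^1$ has degree 2 and $p$ has exact period $n$. Let $\sigma_n(f,p)=(f,f(p))$. We work over $\mathbb C$.

**Previous results.** Manes [Ma] proved that $\mathcal M_2(n)$ is an irreducible surface. Blanc, Canci and Elkies [BCE] proved that $\mathcal M_2(n)$ is rational for $n\le5$ and of general type for $n=6$. They also proved that $\mathcal M_2(n)/\langle\sigma_n\rangle$ is rational for $n\le 6$.

Doyle and Silverman [DS] conjectured that dynamical moduli spaces with sufficiently large preperiodic portraits are of general type. Diaz [Di] recently computed the Kodaira dimension for all unions of cycles with at most six points. General type of $\mathcal M_2(n)$ for all $n\geq 6$ appears as a hypothesis in [Di, Corollary 1.3]. I know of no $n\ge7$ for which the Kodaira dimension of either surface was determined.

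**New results.**

**Theorem A.** *The surface $\mathcal M_2(n)$ is of general type for every $n\ge7$.*

Together with [BCE], this determines the Kodaira dimension for all periods.

**Theorem B.** *The quotient $\mathcal M_2(n)/\langle\sigma_n\rangle$ is of general type for every prime $n\ge7$, and for every sufficiently large integer $n$.*

The bound in the second part is effective but very crude: $n\ge40\cdot9^{40}$. The quotients for smaller composite $n\geq 8$ are not settled here.

**Corollary.** *If an unweighted preperiodic portrait contains a cycle of length at least 6, then every component of its moduli space of quadratic maps is of general type. The same holds for every union of cycles with at least 54 points.*

*Proof.* Each marked point imposes one equation, so every component has dimension at least 2. It maps with finite fibres to some $\mathcal M_2(n)$ with $n\geq6$, and is therefore of general type. For the last statement, a quadratic map has at most $3+2+6+12+30=53$ points of period at most 5. ∎

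**Method.** We construct a 2-form from the operator $1-f_*$ on quadratic differentials. Over a non-archimedean field this operator is an isometry (§3). This bounds the order of the form along every divisor by a sum over the edges of a tree (§4). A combinatorial inequality then produces pluricanonical forms (§5 and §6).

The contraction argument in §3 is due to Thurston [DH], and to Epstein [Ep] in the presence of double poles. The non-archimedean dynamics is guided by Kiwi [K1]; see [K2] for transversality along curves of maps with a periodic critical point. The comparison of source and target trees is in the spirit of [Ra], and the boundary calculation is in the spirit of Harris–Mumford [HM].

We use the following facts from Milnor [Mi].

- The first two elementary symmetric functions $s_1,s_2$ of the fixed-point multipliers $\alpha_1,\alpha_2,\alpha_3$ identify the moduli space $M_2$ of quadratic maps with $\mathbb A^2$.
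- The maps with a nontrivial automorphism form a cubic curve $\Delta(s_1,s_2)=0$.
- If no $\alpha_i$ equals 1, the *index formula* $\sum1/(1-\alpha_i)=1$ holds, and the map is conjugate to $z(z+\alpha_1)/(\alpha_2z+1)$.

For basic facts on the Berkovich line, see [Be].

## 2. Set-up

Fix $n\ge7$ and put $N=n-1$. Let $K$ be the function field of $\mathcal M_2(n)$, and let $K_0=K^{\sigma_n}$. Over $K$ we have the generic map $f$, its marked cycle $P$, and the multiplier $\lambda\in K_0$ of $P$. The cross-ratios of $P$ generate $K$ [BCE, §2.2].

The map $\mathcal M_2(n)\to M_2$ is dominant. Hence $f$ has no periodic critical point and no fixed point of multiplier 1.

Let $K'$ be obtained from $K$ by adjoining the critical points. Placing these at $0$ and $\infty$, write
$$f(z)=M(z^2),\qquad P=\{z_i\}_{i\in\mathbb Z/n},\qquad w_i=z_i^2,\qquad M(w_i)=z_{i+1},$$
with $M$ a Möbius map. The $w_i$ are distinct, and the ratios $z_i/z_j$ generate $K'$. The extension $K'/K_0$ is Galois, with automorphisms of the form $z_i/z_j\mapsto(z_{i+k}/z_{j+k})^{\pm1}$. The minus sign corresponds to exchanging the critical points. Put
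$$g_{ij}=\frac{z_i-z_j}{z_i+z_j},\qquad G=\prod_{i\ne j}g_{ij}\in K_0^*.$$

Let $F$ be $K$ or $K_0$. Let $v:F^*\twoheadrightarrow\mathbb Z$ be the valuation of a prime divisor $E$ on a smooth projective model of $F$. Extend $v$ to a completed algebraic closure $L\supset K'$, and put $|\cdot|=e^{-v}$. The residue field of $L$ is abstractly isomorphic to $\mathbb C$. We fix such an isomorphism.

Let $\Lambda_v\subset\Omega_{F/\mathbb C}\otimes L$ be the $\mathcal O_L$-lattice spanned by all $dh/h$ with $h\in F^*$. It has basis $d\pi/\pi,\,dy$, where $\pi$ is a uniformizer and $y$ is a unit that is nonconstant on $E$. All ramification is tame, so $\Lambda_v$ is unchanged if $F$ is replaced by a finite extension.

For a 2-form $\psi$, let $\operatorname{wt}_v(\psi)$ be its valuation relative to $\bigwedge^2\Lambda_v$ (compare [MN]). Extend this by $\operatorname{wt}_v(\psi h^c)=\operatorname{wt}_v(\psi)+c\,v(h)$ for $c\in\mathbb Q$. If $\psi^k$ is a rational $k$-canonical form over $F$, then
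$$\operatorname{ord}_E(\psi^k)=k(\operatorname{wt}_v(\psi)-1).$$

**Criterion.** *Suppose a power of $\psi\neq0$ is defined over $F$. Let $h_1,h_2\in F$ be algebraically independent, and let $\eta>0$ be rational. If $\psi$, $\psi h_1^\eta$ and $\psi h_2^\eta$ have $\operatorname{wt}_v\ge1$ for every $v$, then $F$ is of general type.*

Indeed, a sufficiently divisible power gives three regular pluricanonical forms whose ratios are algebraically independent.

## 3. Non-archimedean rigidity

Let $q=h(z)\,dz^2$ be a rational quadratic differential over $L$. For a point $x$ of the Berkovich line given by a disc of radius $r$, put $\|q\|_x=|h|_x\,r^2$. This does not depend on the coordinate. Put $\|q\|=\sup_x\|q\|_x$.

For a finite set $A\subset \mathbb P^1$ with $\#A\geq3$, let $Q(A)$ be the space of quadratic differentials with at most simple poles, all in $A$. It has dimension $\#A-3$. Write $\operatorname{res}_pq=\operatorname{res}_ph$ and $\omega_{ab}=d\log\frac{z-a}{z-b}$.

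**Lemma 1.** *The unit ball of $Q(A)$ is spanned over $\mathcal O_L$ by the products $\omega_{ab}\omega_{cd}$ with $a,b,c,d\in A$ distinct. If $0\notin A$, the maximum of $|\operatorname{res}_0q|$ on the unit ball of $Q(A\cup\{0\})$ is $\max_{c,d\in A}|1/c-1/d|$.*

*Proof.* The products have norm at most 1. For the second claim, make an affine change of $1/z$, which scales both sides equally. We may then assume that $|c|\ge1$ on $A$, and that $|1/c-1/d|=1$ for some $c,d\in A$.

Now $0$ is the only possible pole in the open unit disc, so $|\operatorname{res}_0q|\le\|q\|$. The residue of $\omega_{0b}\omega_{cd}$ at $0$ is a unit, which proves the second claim. Subtracting an $\mathcal O_L$-multiple of this product removes the pole at $0$. The first claim follows by induction. ∎

**Lemma 2** (after Thurston and Epstein). *Let $R$ be a complex rational map of degree $d\ge2$, and let $q\ne0$ satisfy $R_*q=q$. Suppose every non-simple pole of $q$ is a double pole, fixed by $R$ with multiplier $0<|\rho|\le1$. Then all poles of $q$ are simple, $R$ is not a polynomial, and $d\ne2$.*

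*Proof.* Let $U$ be the union of the $\varepsilon$-discs about the double poles. Then $R^{-1}U$ contains the concentric discs of radius $\varepsilon-O(\varepsilon^2)$, so
$$0\le\int_{\mathbb P^1\setminus U}\bigl(R_*|q|-|R_*q|\bigr)\le\int_{U\setminus R^{-1}U}|q|=O(\varepsilon).$$
Thus there is no cancellation in the sum defining $R_*q$. The rational function $R^*q/q$ is therefore positive almost everywhere, hence constant. Pushing forward gives $R^*q=d\,q$. Comparing leading coefficients at a double pole now shows that there is none.

Consider a point of period $k$ at which $q$ has order $j\ge-1$ and $R^k$ has local degree $e$. Then $e(j+2)=j+2$, so $e=1$. Hence $R$ has no periodic critical point, and is not a polynomial.

The zeros of $q$ form a finite backward invariant set. If nonempty, such a set contains a periodic critical point, so $q$ has no zeros. If $d=2$, each fixed-point multiplier therefore satisfies $\rho=2$ or $\rho^2=2$. Then $1/(1-\rho)\in\{-1,\,-1\pm\sqrt2\}$. Three such numbers cannot sum to 1, contradicting the index formula. ∎

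**Proposition 3.** *For every $q\in Q(P)$ we have $\|q-f_*q\|=\|q\|$.*

*Proof.* Let $I$ be the geodesic joining the critical points. The map $f$ has local degree 2 exactly on $I$. It doubles lengths along $I$ and preserves them elsewhere.

At a type II point $x$, write $f_x$ for the reduction of $f$, which acts on directions. When $\|q\|_x\le1$, write $q_x$ for the reduction of $q$. If $\|q\|_x=1$, then $\log\|q\|$ has slope $-(2+\operatorname{ord}_uq_x)$ in the direction $u$. Every pole of $q_x$ is a direction containing a point of $P$.

Each $f_x$ is separable, so $\|f^*q\|_x=\|q\|_{f(x)}$. Also $f^*f_*q=q+\iota^*q$, where $\iota$ is the deck involution. Hence $\|f_*q\|\le\|q\|$, and push-forward commutes with reduction.

Suppose, for a contradiction, that $\|q\|=1>\|q-f_*q\|$. Then at every type II point $y$,
$$q_y=\sum_{f(x)=y}(f_x)_*q_x.\tag{1}$$
Let $Z=\{x:\|q\|_x=1\}$. By the slope formula, $Z$ is a nonempty finite union of points and compact segments in the convex hull of $P$, with ends of type II. At a type II point $x\in Z$, the poles of $q_x$ have order at most 2. The double poles are exactly the directions along $Z$.

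*Step 1: a normal form.* By the index formula, some fixed-point multiplier has absolute value at most 1. For this proof only, change coordinate so that
$$f(z)=\mu(z+1/z)+\beta,\qquad|\mu|\ge1.$$
View points of types II and III as closed discs. Let $\xi$ be the unit disc, and let $C$ be the set of discs of radius at least 1. Direct calculation gives the following.

- On $C$, the map $f$ acts as $z\mapsto\mu z+\beta$. Thus $f(C)\subset C$. Moreover $f_x$ is affine for $x\in C\setminus\{\xi\}$.
- Every disc containing $0$ has its Berkovich image in $C$.
- A disc $x$ not containing $0$ is mapped onto the disc $f(x)$, and $f_x$ is a polynomial.

In particular, $f$ preserves inclusion among discs whose orbits avoid $C$. The set $I\setminus\{\xi\}$ consists of the two rays $I_\pm$ of discs of radius less than 1 about $\pm1$.

*Step 2: an invariant measure.* Let $Z^1$ be the union of the nondegenerate components of $Z$. Outside a finite subset of $Z^1$, we have $q_x=c(x)\,dz^2/z^2$ in a suitable coordinate, with $c(x)\in\mathbb C^*$ locally constant. Put $c=0$ off $Z^1$.

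Equation (1) gives $c(y)=\sum_{f(x)=y}c(x)/\deg_xf$ outside a finite set. Hence the finite measure $\nu=|c|_{\mathbb C}\cdot(\text{length})$ satisfies $\nu\le f_*\nu$. The total masses agree, so $f_*\nu=\nu$ and $f(Z^1)=Z^1$.

We claim that $\nu(I)=0$. By Poincaré recurrence, almost every $x\in I_+$ returns to $I_+$ infinitely often and is recurrent under every iterate of $f$. The orbit of such a point avoids $C$. If $f^k(x)\in I_+$, the discs $x$ and $f^k(x)$ are nested, so the sequence $(f^{jk}(x))_j$ is monotone. Recurrence then forces $f^k(x)=x$.

But $f^k$ is piecewise affine on $I_+$ and stretches lengths by at least 2. So there are only countably many such $x$, and $\nu(I_+)=0$. The same argument applies to $I_-$.

*Step 3: $f$ has finite order on $Z$.* By Step 2, $Z\cap I$ is finite. Thus $f:Z^1\to Z^1$ is a surjective piecewise isometry. Comparing total lengths, distinct germs of segments have distinct images. So $f$ is injective on each component, and permutes the components isometrically.

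By (1), every isolated point of $Z$ has a preimage in $Z$, which is necessarily isolated. So $f$ permutes these points too.

Consequently $q_{f(x)}=(f_x)_*q_x$ on $Z$, and some iterate $\varphi$ of $f$ is the identity on $Z$. Each $\varphi_x$ fixes every double pole of $q_x$ with local degree 1.

We will use the following observation twice.

(∗) *Suppose an iterate $f^k$ fixes a segment with type II ends pointwise, with local degree 1 in its interior. Then its multipliers at the two inward directions at the ends are reciprocal.*

To see this, put the segment on $[0,\infty]$. The reduction of $f^k(z)/z$ is then one constant $\rho$ along the open segment. The two multipliers are $\rho$ and $1/\rho$.

*Step 4: $Z\cap I=\emptyset$.* Call $x\in Z$ a vertex if $q_x$ has at least three poles or $\deg\varphi_x\ge2$. There are finitely many vertices, and they include all ends and branch points of $Z$. At a vertex of degree 1, the map $\varphi_x$ permutes at least three poles, so it has finite order.

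Suppose there is a vertex of degree at least 2. If one of its double poles is repelling, follow that direction to the next vertex. By (∗), the new vertex has an attracting double pole, so it too has degree at least 2. Repeating this never backtracks. We therefore reach a vertex $y$ of degree at least 2 with no repelling double pole. By Lemma 2, $q_y$ has only simple poles.

Apply Lemma 2 again, now to the reduction $R_y$ of the first return map at $y$. If $y\notin C$, then $R_y$ is a polynomial. If $y\in C$, its cycle meets $I$ only at $\xi$, so $\deg R_y=2$. Both are impossible.

*Step 5: conclusion.* Now $f_x$ is affine at every type II point $x\in Z$. We claim that the finite poles of $q_x$ form a single orbit under the reduced first return map $R_x$.

The discs in the cycle of $x$ are pairwise disjoint. In $C$ this holds because they have equal radii, and outside $C$ it follows from monotonicity. The finite poles along this cycle are thus disjoint open discs, each meeting $P$, and the reductions of $f$ permute them. Each of these discs not containing $0$ is mapped by $f$ into the next.

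If one cycle of pole discs avoids $0$, its union is forward invariant and so contains all of $P$. It is then the only cycle. Otherwise every cycle includes the disc containing $0$, and again there is only one. This proves the claim.

Take a component $W$ of $Z$. Let $y_1$ be its largest disc and $y_0$ a minimal one. At $y_1$, the direction $\infty$ is not a double pole. At $y_0$, all finite poles are simple. A quadratic differential on $\mathbb P^1$ has degree $-4$, so in both cases there are at least two finite poles. Hence $R_{y_0}$ and $R_{y_1}$ are nontrivial rotations, and in each case the finite poles form a free orbit.

In a suitable affine coordinate, $q_{y_0}=h(z)\,dz^2/(z^r-1)$, where $r$ is the order of $R_{y_0}$ and $h$ is a polynomial. Invariance gives $z^2h\in\mathbb C[z^r]$, so $\deg h\ge r-2$. Thus $\infty$ is a double pole, and $y_0\ne y_1$.

Let $k$ be the period of $y_0$. The map $f^k$ preserves $W$. It fixes $y_1$, the only point of $W$ at which $\infty$ is not a direction along $Z$. So it fixes $[y_0,y_1]$ pointwise. Its reduction at $y_1$ is a power of $R_{y_1}$ that fixes a finite pole, hence is the identity. By (∗), $R_{y_0}$ has multiplier 1 at $\infty$. This is impossible for a nontrivial rotation. ∎

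## 4. A 2-form and its orders

We return to the coordinates of §2.

### The form

Let $V=\{M(0),M(\infty)\}$ be the set of critical values. Working over $K'$, define
$$\partial:Q(P\cup V)\to\Omega_{K'/\mathbb C},\qquad \partial q=\sum_{p\neq\infty}\operatorname{res}_p(q)\,dp.$$
Computing residues gives
$$\partial(\omega_{ab}\omega_{cd})=d\log\frac{(a-c)(b-d)}{(a-d)(b-c)}.\tag{2}$$
So $\partial$ is independent of the coordinate. It is surjective, since its image contains every $d\log(w_i/w_j)$.

Suppose $q\in Q(P)$ has residue $r_i$ at $z_i$. Its push-forward under $z\mapsto z^2$ has residue $r_i/(2z_i)$ at $w_i$. Since $dw_i=2z_i\,dz_i$, we get $\partial f_*q=\partial q$. Proposition 3 and a dimension count give the first of two exact sequences:
$$0\to Q(P)\xrightarrow{1-f_*}Q(P\cup V)\xrightarrow{\ \partial\ }\Omega_{K'/\mathbb C}\to0,$$
$$0\to Q(P)\hookrightarrow Q(P\cup V)\xrightarrow{\ \mathrm{res}\ }K'\oplus K'\to0.$$
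In the second, the residues at $V$ are taken in the local coordinates $w$ and $1/w$, where $w=M^{-1}(z)$.

Taking determinants identifies $K'$ with $\bigwedge^2\Omega_{K'/\mathbb C}$. Let $\Theta$ be the image of 1, and put
$$\theta=\Theta/\lambda.$$
The construction is unchanged by rescaling $z$ or relabelling $P$. It changes sign when the critical points are exchanged. Hence $\theta^2$ is a nonzero rational bicanonical form over $K_0$.

### The tree

Fix $v$. Let $\mathcal T$ be the convex hull of $0,\infty,w_1,\dots,w_n$. An *edge* will mean a segment between adjacent branch points of $\mathcal T$. There are two kinds.

- An *axial edge of type $m$* lies on $[0,\infty]$ and has $m$ of the $w_i$ on the side of $0$, with $1\le m\le N$. Let $\ell(e)$ be half its length. This is the length of its preimage under squaring.
- Any other edge has two lifts under squaring, with $a$ and $b$ of the $z_i$ beyond them as seen from the axis. It has *type $(a,b)$*, where $a\ge b\ge0$ and $2\le a+b\le n$. Let $\ell(e)$ be its length.

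An edge with $a+b=n$ is called the *root*. There is at most one, and if it exists there are no axial edges. Let $\ell_0$ be its length, or $0$ if there is no root. Let $H$ be the sum of $\ell(e)$ over the axial edges.

Call an edge *special* if it is axial or has $b\ge1$. Let $D$ be the sum of $\ell(e)$ over the special edges.

Let $\tau_v$ be the total length of the bounded edges of the convex hull of $P$. Then $\tau_v\le2\sum_e\ell(e)$, and $|v(\chi)|\le\tau_v$ for every cross-ratio $\chi$ of $P$.

**Lemma 4.** *We have $\operatorname{wt}_v(\Theta)\ge2H-\ell_0$ and*
$$v(G)=\sum_{(a,b)}\ell(e)\bigl((a-b)^2-a-b\bigr).\tag{3}$$
*For every function $\Phi$ on $\{0,\dots,n\}$ with $\Phi(0)=0$ and $\Phi(m)=\Phi(n-m)$,*
$$\Phi(1)\log|\lambda|=\sum_{(a,b)}\ell(e)\bigl(\Phi(a)+\Phi(b)-\Phi(a+b)\bigr)-\sum_{\rm axial}\ell(e)\Phi(m).\tag{4}$$

*Proof.* Both injections $Q(P)\to Q(P\cup V)$ are isometric, by Proposition 3. So each carries a basis of the unit ball to part of a basis of the unit ball. By Lemma 1 and (2), $\partial$ maps the unit ball into $\Lambda_v$.

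Apply Lemma 1 twice, adding first $0$ and then $\infty$ to the $w_i$. This shows that $\mathrm{res}$ maps the unit ball onto a lattice whose determinant $s$ satisfies
$$|s|=\max_{i,j}|1/w_i-1/w_j|\cdot\max_i|w_i|=e^{2H-\ell_0}.$$
Thus $s\Theta\in\bigwedge^2\Lambda_v$, which proves the first claim.

Consider the rays from the axis to the points $\pm z_i$. The number $v(g_{ij})$ is the length shared by the rays to $z_i$ and $z_j$, minus the length shared by the rays to $z_i$ and $-z_j$. An edge of type $(a,b)$ therefore contributes $\ell(e)\bigl(a(a-1)+b(b-1)-2ab\bigr)$ to $v(G)$. This gives (3).

For (4), truncate the hull of the $z_i$ at very small discs $x_i$ about $z_i$. Truncate the hull of the $w_i$ at the images of the $x_i$ under squaring. In each tree, give density $\Phi(m)$ to a segment with $m$ ends on one side. Comparing edges with their lifts shows that the first mass minus the second is the right side of (4).

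On the other hand, $M$ carries the second tree isometrically onto the hull of $P$ truncated at the discs $f(x_i)$. The radius of $f(x_i)$ is $|f'(z_i)|$ times that of $x_i$. So the difference of the masses is also $\Phi(1)\sum_i\log|f'(z_i)|$. ∎

**Lemma 5.** *Suppose $v(K^*)=\mathbb Z$. Then $\ell_0\in\frac12\mathbb Z$, and $\ell(e)\in\mathbb Z$ for every edge other than the root. If there are no edges, then $\operatorname{wt}_v(\theta)\ge1$.*

*Proof.* Integrality is clear if $K'/K$ is unramified at $v$. If it is ramified, the Galois involution negates each $g_{ij}$, so $v(g_{ij})\in\frac12+\mathbb Z$. Then all $w_i/w_j$ reduce to 1, and the rays to $w_i$ and $w_j$ separate at distance $|v(g_{ij})|$ from the axis. So there is a root, of length in $\frac12+\mathbb Z$, and all other lengths are integers.

Suppose there are no edges. Then $K'/K$ is unramified, and $s$, $\lambda$ and all cross-ratios of $P\cup V$ are units. By the proof of Lemma 4, $\theta$ is an $\mathcal O_L$-combination of forms $d\log\chi\wedge d\log\chi'$, with $\chi,\chi'$ units of $K'$. These forms lie in $\mathcal O_L\,d\pi\wedge dy$. ∎

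### Edge costs

For rational $\gamma>0$, Lemma 4 gives
$$\operatorname{wt}_v(\theta G^{\gamma/N})\ \ge\ A_\gamma:=2H-\ell_0+\log|\lambda|+\frac\gamma Nv(G).$$
Apply (4) with $\Phi(m)=1+t(m-1)(n-m-1)/N^2$ for $1\le m\le N$. For **every** real $t$ we obtain $A_\gamma=\sum_e\ell(e)\kappa(e)$, with the following *costs* $\kappa$. Here $x=(a+b)/N$.

| Edge | Cost $\kappa$ | Extra term if it is the root |
|---|---|---|
| axial, type $m$ | $1-t(m-1)(n-m-1)/N^2$ | |
| $(a,b)$ with $b\ge1$ | $1-\frac tN+\frac t2x^2-\gamma x+(a-b)^2\left(\frac\gamma N-\frac t{2N^2}\right)$ | $-t/N$ |
| $(a,0)$ | $\gamma a(a-1)/N$ | $-1$ |

## 5. Proof of Theorem A

In this section $v(K^*)=\mathbb Z$ and $\gamma=1$.

**Proposition 6.** *If $\mathcal T$ has an edge, then $A_1\ge1$. Equality is possible only if there is exactly one edge, it has $\ell=1$, and either*

1. *it is axial of type $1$ or $n-1$; or*
2. *$n=7$ and it has type $(3,1)$.*

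*Proof.* Take $t=2$. An axial edge costs more than $\frac12$. A special root costs at least $1-3/N\ge\frac12$. Any other special edge costs at least $\frac34-\frac2N\ge\frac5{12}$. The remaining edges also have positive cost. Hence $A_1\geq\frac{25}{24}$ if $D\ge\frac52$. By Lemma 5 we may assume $D\le2$.

Consider the real vector space with basis $[m]$, $2\le m\le n/2$. Put $[n-m]=[m]$ and $[0]=[1]=0$. Define the *class* $\mathrm{cl}(e)$ to be $-[m]$ for an axial edge, and $[a]+[b]-[a+b]$ otherwise. Applying (4) to all $\Phi$ with $\Phi(1)=0$ gives
$$\sum_e\ell(e)\,\mathrm{cl}(e)=0.\tag{5}$$

The cost of an edge of class zero does not depend on $t$. Since all costs are positive for $t=2$, the number $A_1$ is at least the contribution of any set of edges of class zero. The inequality is strict if there is any further edge. A root of type $(n,0)$ contributes at least $N/2>1$, so we may assume there is none.

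From now on we use $t=0$. An axial edge then costs 1, and an edge with $b\ge1$ costs
$$1+\frac{(a-b)^2-a-b}N.$$

*Case 1: there is no special edge.* An edge $(a,0)$ with $a\ge n/2$ contributes at least $a(a-1)/N>1$. So assume all edges have $a<n/2$.

The hulls of the $z_i$ and of the $w_i$ induce the same bipartitions of $\mathbb Z/n$. Since $M(w_i)=z_{i+1}$, the collection of their smaller sides is invariant under translation. These sides therefore cover $\mathbb Z/n$, and
$$A_1\ge\sum_e a(a-1)/N\ge n/N>1.$$

*Case 2: some special edge has class zero.* There are three possibilities.

- An axial edge of type $1$ or $n-1$ contributes $\ell\ge1$.
- A root of type $(n-1,1)$ contributes at least $(n-3)/2>1$.
- An edge of type $(a,1)$ with $n=2a+1$ contributes $\ell\,(1+a(a-3)/N)\ge1$. Equality requires $\ell=1$ and $n=7$.

This gives the assertion in this case.

*Case 3: special edges exist, and all have nonzero class.* By (5) there are at least two. Since $D\le2$, Lemma 5 shows that there are exactly two, say $e$ and $e'$. Non-special edges have positive cost and can be discarded.

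If neither has $b\ge2$, then neither is the root, and each costs at least $1-2/N\ge\frac23$. So $A_1\geq\frac43$.

Otherwise let $e$ have type $(a,b)$ with $b\ge2$. The sum of the coefficients of $\mathrm{cl}(e)$ is 1 if $a+b\le n-2$, and 2 otherwise. By (5), $\mathrm{cl}(e')$ has negative coefficient sum. So $e'$ is axial or of type $(1,1)$, its coefficient sum is $-1$, and $\ell(e')=1$.

Suppose $e$ is the root. Then $e'$ has type $(1,1)$, and (5) forces $\ell(e)=\frac12$ and $b=2$. Since $(n-4)^2\ge n$, the edge $e$ costs at least 1. Hence $A_1\ge\frac12+\frac23>1$.

Suppose $e$ is not the root. Then $\ell(e)=1$ and $a+b\le n-2$, so $e$ has positive cost. If $e'$ is axial, this already gives $A_1>1$. If $e'$ has type $(1,1)$, then (5) reads $[a]+[b]=[a+b]+[2]$. This forces $b=2$ and $n=2a+2$, so $n\geq8$. Now $e$ costs $1+(a^2-5a+2)/N\ge1-4/N$, and $A_1\ge2-6/N>1$. ∎

To remove exception (2), we use the Möbius invariant function
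$$u=\prod_i\frac{z_i-z_{i+2}}{z_i-z_{i+1}}\in K_0^*.$$
Let a bounded edge of the hull of $P$ cut off the index set $S$. Its contribution to $v(u)$ is its length times
$$\#\{i\in S:i+2\in S\}-\#\{i\in S:i+1\in S\}.$$
In particular $|v(u)|\le n\tau_v$.

**Proposition 7.** *There are rational numbers $\eta,\varepsilon>0$ such that $\psi=\theta\,G^{1/N}u^\eta$ satisfies*
$$\operatorname{wt}_v(\psi)\ge1+\varepsilon\tau_v\tag{6}$$
*for every divisorial valuation with $v(K^*)=\mathbb Z$.*

*Proof.* If there are no edges, or in exception (1), then $\tau_v=0$. Here (6) follows from Lemma 5 and Proposition 6.

Suppose $A_1>1$. The costs for $t=0$ show that $A_1\in\frac1{2N}\mathbb Z$, so $A_1-1\ge A_1/(2N+1)$. For $t=2$, the finitely many possible costs are all positive. Hence $A_1\ge1+\varepsilon_0\tau_v$ for a rational $\varepsilon_0>0$ depending only on $n$. With $\eta=\varepsilon_0/(2n)$, we get $\operatorname{wt}_v(\psi)\ge1+\varepsilon_0\tau_v/2$.

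In exception (2), the hull of the $z_i$ has one bounded edge. It has length 1 and cuts off a three-element set $S\subset\mathbb Z/7$. The bounded edge of the hull of the $w_i$ cuts off a set $S\cup\{j\}$. Applying $M$, we see that $(S\cup\{j\})+1$ is the complement of $S$.

So $S$ has no two consecutive elements, and its cyclic gaps are $2,2,3$. Thus $v(u)=2$ and $\tau_v=1$. We may therefore take $\varepsilon=2\eta$ in all cases. ∎

Choose two algebraically independent cross-ratios $h_1,h_2$ of $P$. Since $v(h_j)\ge-\tau_v$, inequality (6) gives $\operatorname{wt}_v(\psi h_j^\varepsilon)\ge1$ for every $v$. The Criterion proves Theorem A. ∎

## 6. Proof of Theorem B

Now $v$ is a divisorial valuation normalized by $v(K_0^*)=\mathbb Z$.

### Prime periods

Let $n\ge7$ be prime. We show that (6) still holds. If $K/K_0$ is unramified at $v$, this is Proposition 7.

Otherwise the inertia group in $\mathrm{Gal}(K'/K_0)$ contains the shift $z_i/z_j\mapsto z_{i+1}/z_{j+1}$. So the ratios $z_{i+1}/z_i$ are units with a common residue $\zeta$, and $\zeta^n=1$. Normalize $z_0=1$.

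Suppose $\zeta\ne1$. Then the $z_i$ have distinct reductions, and so do the $w_i$. Hence $M$ reduces to a Möbius map $\bar M$, and $\bar M(z^2)=\zeta z$ has $n>3$ solutions. This is impossible.

So $\zeta=1$, and there is a root of type $(n,0)$. There is no other edge. Indeed, the translates of its index set would be pairwise equal or disjoint, which is impossible for a proper subset of $\mathbb Z/n$ with at least two elements. Thus $\tau_v=0$, and Lemma 4 gives
$$\operatorname{wt}_v(\theta)\ge-\ell_0,\qquad v(G)=nN\ell_0.$$

Put $U=\prod_ig_{i,i+1}$, so that $v(U)=n\ell_0$. Since $n$ is odd, $\theta U$ is invariant under $\mathrm{Gal}(K'/K_0)$. It is therefore a rational 2-form over $K_0$, and $\operatorname{wt}_v(\theta U)$ is an integer. Since
$$\operatorname{wt}_v(\psi)=\operatorname{wt}_v(\theta U)\ge N\ell_0>0,$$
inequality (6) holds.

Consider the coefficients of the characteristic polynomials over $K_0$ of the cross-ratios of $P$. They generate a field of transcendence degree 2, and each has valuation at least $-n\tau_v$. Choose two that are algebraically independent, and apply the Criterion with exponent $\varepsilon/n$. This proves the prime case.

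### Large periods

Let $n\ge40\cdot9^{40}$. Take $\gamma=2$ and $t=3$ in the table. Since $1+\frac32x^2-2x\ge\frac13$ and $N\ge72$, we get
$$A_2\ \ge\ \frac D4+\frac1N\sum_{(a,b)}\ell(e)(a-b)^2\ \geq\ 0.\tag{7}$$
Put $\delta=-\min(0,v(s_1),v(s_2))$. This is a nonnegative integer.

**Lemma 8.** *We have $A_2\ge5\delta$.*

*Proof.* Assume $\delta>0$, and order the multipliers so that $|\alpha_1|\ge|\alpha_2|\ge|\alpha_3|$. Then $|\alpha_1|>1$, and the index formula gives $|\alpha_2|\ge1\ge|\alpha_3|$. Hence $\delta\le\log|\alpha_1\alpha_2|$. Use the coordinate in which
$$f(z)=\frac{z(z+\alpha_1)}{\alpha_2z+1},\qquad\iota(z)=-\frac{z+\alpha_1}{\alpha_2z+1}.$$
Both critical points have absolute value $R=|\alpha_1/\alpha_2|^{1/2}$.

The annulus $\mathcal A=\{1/|\alpha_2|<|z|<|\alpha_1|\}$ is mapped into the open disc $B$ of radius $R^2$ about $\alpha_1/\alpha_2$. If $|\alpha_2|=1$, then $B\cap\mathcal A=\emptyset$. If $|\alpha_2|>1$, then $f$ strictly contracts $B$ into itself, so $P\cap\mathcal A=\emptyset$. In both cases at most half of $P$ lies in $\mathcal A$.

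For $1/|\alpha_2|<\rho<R$ and $k\ge0$, let $x_k$ be the disc of radius $\rho|\alpha_1|^{-k}$ about $0$. Let $a_k$ and $b_k$ count the points of $P$ in this disc and in its image under $\iota$.

For $k=0$, these two discs cover the complement of $\mathcal A$, so $a_0+b_0\ge n/2$. For $k\ge1$, the map $f$ sends the disc $x_k$ onto $x_{k-1}$, so $a_k+b_k=a_{k-1}$.

Identify $\mathcal T$ with the hull of $P\cup V$ by means of $M$. Apart from finitely many $\rho$, if $a_k+b_k\ge2$ then $f(x_k)$ lies on a non-axial edge of unordered type $\{a_k,b_k\}$. We claim that the densities in (7) at the points $f(x_0),\dots,f(x_{39})$ sum to at least 10.

If $|a_k-b_k|\le(a_k+b_k)/3$ for all $k<40$, then all forty points lie on special edges, and each contributes at least $\frac14$. Otherwise, at the first failure we have $a_k+b_k\ge3^{-k}n/2$. That point alone contributes
$$(a_k-b_k)^2/N\ge n/(4\cdot9^{40})\ge10.$$
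This proves the claim.

As $k$ and $\rho$ vary, the $x_k$ are distinct points on a ray that $f$ maps isometrically. The variable $\log\rho$ ranges over an interval of length $\frac12\log|\alpha_1\alpha_2|\ge\delta/2$. Integrating the claim gives $A_2\ge5\delta$. ∎

We apply the Criterion to $\phi=\theta\,G^{2/N}\Delta(s_1,s_2)$, with $h_j=s_j$ and exponent 1.

If $\delta\ge1$, all three forms have weight at least $5\delta-3\delta-\delta\ge1$. If $\delta=0$ and $v(\Delta)\ge1$, they have weight at least 1 by (7). It remains to show that $\operatorname{wt}_v(\theta G^{2/N})\ge1$ when $\delta=v(\Delta)=0$.

Over $\{\Delta\ne0\}$, the space of quadratic maps is a $\mathrm{PGL}_2$-torsor over its quotient. By Hensel's lemma, $f$ has a model with good reduction over the maximal unramified extension $F^{\rm ur}$ of the completion of $K_0$. Its critical points have distinct reductions. So we may take this model to be $M(z^2)$, where $M$ has good reduction.

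The set $P$ is defined over $F^{\rm ur}$, because $f$ has no automorphisms. It reduces to a cycle of some length $n/r$, with $r$ points of $P$ in each residue class. The Galois group of $F^{\rm ur}(P)/F^{\rm ur}$ acts freely on $P$, by powers of $f$, and preserves these classes. So the ramification index is at most $r$.

If $r=1$, then $v(K^*)=\mathbb Z$ and $v(G)=v(u)=0$. Proposition 7 gives $\operatorname{wt}_v(\theta)\ge1$.

If $r\ge2$, the reduced cycle contains no critical point. Otherwise $f^n$ would strictly decrease the distance between two points of $P$ in the same class. Therefore $\mathcal T$ has $n/r$ edges of type $(r,0)$, each of length at least $1/r$. By (7),
$$A_2\ge\frac1N\cdot\frac nr\cdot\frac1r\cdot r^2=\frac nN>1.$$
This completes the proof of Theorem B. ∎
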